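\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}

\title[Calder\'on-Zygmund estimates]{Calder\'on-Zygmund estimates for the degenerate complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complex Monge-Amp\`ere equation on a compact K\"ahler manifold of dimension $n$ gains $2/n$ derivatives in the Sobolev scale, without any lower bound on the density $f$. If $f^{1/n}\in W^{s,q}$, with $0\le s<2-\frac2n$, $q\ge n$ and $(s,q)\neq(0,n)$, then the solution lies in $W^{s+2/n,q}$. In particular an $L^p$ density has its potential in $W^{2/n,np}$. The gain is optimal. We give applications to gradient estimates, and we prove a $W^{2,q}$-estimate. The proofs rest on an Alexandrov-Bakelman-Pucci type inequality for mixed Monge-Amp\`ere measures.
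\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classical Calder\'on-Zygmund estimate says that on a compact manifold, for $1<q<\infty$,
\[
\|u\|_{W^{s+2,q}}\le C\left(\|\Delta u\|_{W^{s,q}}+\|u\|_{L^q}\right).
\]
Here $W^{s,q}=(1-\Delta)^{-s/2}L^q$, which is the usual Sobolev space when $s$ is an integer. In complex dimension one, this describes the regularity of a K\"ahler potential in terms of its volume form. We prove the corresponding estimate in higher dimensions.

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$. Write $\omega_\varphi=\omega+\ddc\varphi$ and $\Delta=\tr_\omega\ddc$, and consider
\begin{equation}\label{CMA}
\omega_\varphi^n=f\omega^n,\qquad \omega_\varphi\ge0,\qquad \sup_M\varphi=0 .
\end{equation}
Throughout, $f\geq0$, $\int_Mf\omega^n=\int_M\omega^n$, and $\|f\|_{L^{p_0}}\le K$ for some $p_0>1$. By Ko\l odziej \cite{K98,K03,K08}, there is a unique continuous solution, and it is bounded in $C^{\epsilon_0}$ in terms of $M,\omega,p_0,K$, for some $\epsilon_0>0$. The density may vanish on an arbitrary set.

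\begin{theorem}\label{CZ}
Let $0\le s<2-\frac2n$ and $n\le q<\infty$, with $(s,q)\ne(0,n)$. If $f^{1/n}\in W^{s,q}$, then $\varphi\in W^{s+\frac2n,q}$ and
\[
\|\varphi\|_{W^{s+\frac2n,q}}\le C\,\|f^{1/n}\|_{W^{s,q}},
\]
where $C$ depends only on $M,\omega,s,q,p_0,K$. In particular, for $1<p<\infty$,
\begin{equation}\label{Lp}
\|\varphi\|^n_{W^{\frac2n,np}}\le C\,\|f\|_{L^p}.
\end{equation}
\end{theorem}

By Sobolev embedding, the hypothesis already gives $f\in L^{p_0}$ for some $p_0>1$. For $n=1$, inequality \eqref{Lp} would be the classical $W^{2,p}$-estimate.

In real dimension $2n$, Sobolev embedding costs $2n/q$ derivatives. For solutions of \eqref{CMA} it costs only $2/q$. We write $C^\gamma=C^{1,\gamma-1}$ for $1<\gamma<2$.

\begin{theorem}\label{Holder}
Under the assumptions of Theorem \ref{CZ}, for every $0<\gamma<s+\frac2n-\frac2q$ we have $\|\varphi\|_{C^\gamma}\le C\|f^{1/n}\|_{W^{s,q}}$, where $C$ depends also on $\gamma$.
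\end{theorem}

None of the exponents in these two theorems can be increased; see Proposition \ref{sharp}.

For $L^p$ densities, earlier work has concentrated on the modulus of continuity. After \cite{K08,DDGHKZ} and work of Hu and Zhou, Jin, Liu and Zhang \cite{JLZ} obtained the optimal H\"older exponent $\frac2n(1-\frac1p)$, endpoint included. This is the exponent of Theorem \ref{Holder} for $s=0$. It does not imply \eqref{Lp}. On a surface, for instance, interpolating it with the bound for the mass of $\Delta\varphi$ gives $\nabla\varphi\in L^r$ for $r<p+1$, whereas \eqref{Lp} gives $\nabla\varphi\in L^{2p}$. When $f$ is continuous and positive, there is now a second order theory: see Chen and He \cite{CH}, the Schauder estimate of Li, Wang and Zheng \cite{LWZ}, and the $W^{2,p}$-estimates of Seyyedali \cite{Sey}. These results need a positive lower bound for $f$. We know of no earlier form of Theorem \ref{CZ}, even for $s=0$ and $n=2$.

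Our first application concerns the gradient. B\l ocki \cite{B09} bounded it when $f^{1/n}$ is Lipschitz. Guo, Phong and Tong \cite{GPT24} passed to integral conditions by the Alexandrov-Bakelman-Pucci (ABP) estimate. Guo, Phong and Sturm \cite{GPS} used a bound for $\int|\nabla\log f|^qf\omega^n$ with $q>n$. Liu \cite{Liu} reached $q=n$, up to a logarithm, by means of his complex ABP estimate, which is the starting point of this paper. Guo and Song \cite{GS} recently gave explicit bounds in terms of $\|\nabla f^{1/n}\|_{L^q}$, $q>n$. All these results assume one full derivative of the density and conclude that $\varphi$ is Lipschitz.

\begin{corollary}\label{gradient}
Let $\varphi$ solve \eqref{CMA}.
\begin{enumerate}
\item If $n=2$ and $1<p<\infty$, then $\|\nabla\varphi\|^2_{L^{2p}}\le C\|f\|_{L^p}$.
\item If $n\ge3$ and $n\le q<\infty$, then $\|\nabla\varphi\|_{L^q}\le C\|f^{1/n}\|_{W^{1-\frac2n,q}}$.
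\item If $f^{1/n}\in W^{s,q}$ with $q>n$ and $s>1-\frac2n+\frac2q$, then $\nabla\varphi$ is H\"older continuous. If $s=1$, then $\varphi\in C^{1,\gamma}$ for all $\gamma<\frac2n-\frac2q$.
\end{enumerate}
\end{corollary}

By H\"older's inequality, the hypothesis of \cite{GPS} implies that of (3) with $s=1$. So it gives a $C^{1,\gamma}$-bound, and less than one derivative of the density is enough. We do not treat the borderline $\gamma=s+\frac2n-\frac2q$, to which the endpoint results of \cite{JLZ,Liu} belong.

At the top of the scale we have the following $L^q$ version of B\l ocki's theorem \cite{B03} that $\Delta\varphi$ is bounded when $f^{1/(n-1)}\in C^{1,1}$.

\begin{theorem}\label{W2q}
If $f^{1/(n-1)}\in W^{2,p}$ with $n-1<p<\infty$, then $\varphi\in W^{2,\frac{np}{n-1}}$. Its norm is bounded in terms of $M,\omega,p$ and $\|f^{1/(n-1)}\|_{W^{2,p}}$.
\end{theorem}

The complex ABP estimate of \cite{Liu} bounds the maximum of a subsolution. The main tool here bounds the mixed masses of its superlevel sets instead, and it contains no constant.

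\begin{theorem}\label{ABP}
Let $\omega,\tilde\omega$ be K\"ahler forms on $M$, $\Phi\in C^0(M)$ and $t\in\RR$. Let $H\ge0$ be upper semicontinuous on $M$. Suppose that
\begin{equation}\label{visc}
\tr_{\tilde\omega}(\omega-\ddc\Phi)\le nH\quad\text{on }\{\Phi>t\}
\end{equation}
in the viscosity sense. That is, $\tr_{\tilde\omega}\omega_P\le nH$ at each point of $\{\Phi>t\}$ where $P+\Phi$ has a local maximum, for every smooth $P$. Then for $1\le m\le n$,
\[
\int_{\{\Phi>t\}}\omega^m\wedge\tilde\omega^{n-m}\le\int_{\{\Phi>t\}}H^m\,\tilde\omega^n .
\]
\end{theorem}

This is a form of the comparison principle for complex Hessian equations \cite{DK}. We prove it with an auxiliary equation, in the spirit of Chen and Cheng \cite{CC} and Guo, Phong and Tong \cite{GPT23}. What matters is the choice $\tilde\omega=\omega_\varphi$, $m=n-1$. The left side is then the mass of $n+\Delta\varphi$ on $\{\Phi>t\}$, and the right side involves only $H$ and $f$. We take for $\Phi$ a maximal function of the ball averages of $\varphi$, and show that $H$ vanishes except where $f^{1/n}$ is dominated by its own oscillation. Letting the radius of a regularization vary holomorphically goes back to Kiselman \cite{Ki} and Demailly \cite{De}. Weighted maximal functions of ball averages, and a comparison principle that keeps one factor of the unknown form, also appear in \cite{JLZ}.

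Section 2 contains the proofs of Theorems \ref{ABP} and \ref{W2q}. The differential inequality for $\Phi$ is derived in Section 3. Theorem \ref{CZ} is proved in Section 4, and Theorem \ref{Holder} and Corollary \ref{gradient} in Section 5. The examples are in the appendix.

It suffices to prove all estimates for smooth positive $f$, for which $\varphi$ is smooth and $\omega_\varphi>0$ by Yau's theorem \cite{Yau}. Indeed, replace $f^{1/n}$ (or $f^{1/(n-1)}$) by its image under $e^{\epsilon\Delta}$, and restore the total mass by a constant factor that tends to $1$. The norms in the hypotheses grow at most by a factor tending to $1$. The solutions converge uniformly by the stability theorem of \cite{K03}, and the norms in the conclusions are lower semicontinuous. From now on $f$ is smooth and positive, and
\[
\mu=\omega_\varphi\wedge\omega^{n-1}=\tfrac1n(n+\Delta\varphi)\,\omega^n .
\]

\section{Mixed version of the complex ABP-estimate}

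We use the following theorem of Sz\'ekelyhidi \cite[Proposition 21]{Sz}. For every smooth $h>0$ there are $c>0$ and a smooth $P$ such that the eigenvalues of $\omega_P$ with respect to $\tilde\omega$ lie in the cone $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$ and
\begin{equation}\label{aux}
\omega_P^m\wedge\tilde\omega^{n-m}=c\,h\,\tilde\omega^n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ABP}]
Fix $t'>t$. Define $V$ by $\omega^m\wedge\tilde\omega^{n-m}=V\tilde\omega^n$, and set
\[
h_0=H^m\mathbf 1_{\{\Phi\ge t'\}}+V\mathbf 1_{\{\Phi\le t'\}} .
\]
This function is upper semicontinuous. Take a smooth $h>h_0$ and solve \eqref{aux}. Let $x$ be a maximum point of $P+\max(\Phi,t')$.

If $\Phi(x)>t'$, then $P+\Phi$ has a maximum at $x$. By \eqref{visc} and Maclaurin's inequality in $\Gamma_m$,
\[
ch\le\left(\tfrac1n\tr_{\tilde\omega}\omega_P\right)^m\le H^m\quad\text{at }x.
\]
If $\Phi(x)\le t'$, then $P$ has a maximum at $x$, so $\omega_P\le\omega$ there. Since $\sigma_m$ is monotone in $\Gamma_m$, we get $ch\le V$ at $x$. In both cases $ch(x)\le h_0(x)$, so $c<1$.

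By Stokes' theorem,
\[
\int_MV\tilde\omega^n=c\int_Mh\,\tilde\omega^n\le\int_Mh\,\tilde\omega^n.
\]
Letting $h$ decrease to $h_0$ gives $\int_{\{\Phi>t'\}}V\tilde\omega^n\le\int_{\{\Phi\ge t'\}}H^m\tilde\omega^n$. Now let $t'$ decrease to $t$.
\end{proof}

Take $\tilde\omega=\omega_\varphi$ and $m=n-1$, multiply by $\sigma e^{\sigma t}$ with $\sigma>0$, and integrate in $t$. If \eqref{visc} holds on $\{\Phi>t_0\}$, where $t_0\ge-\infty$, we obtain
\begin{equation}\label{integrated}
\int_Me^{\sigma\Phi}d\mu\le e^{\sigma t_0}\int_M\omega^n+\int_Me^{\sigma\Phi}H^{n-1}f\,\omega^n .
\end{equation}
Only the continuity of $\max(\Phi,t_0)$ is needed here.

\begin{proof}[Proof of Theorem \ref{W2q}]
Put $q=\frac{np}{n-1}>n$, $h=f^{1/(n-1)}$ and $T=n+\Delta\varphi$. Since $W^{2,p}\subset L^{np}$, the norm $\|f\|_{L^q}$ is bounded, and hence so is $\|\varphi\|_{L^\infty}$. Yau's inequality (see \cite{Yau} or \cite[Lemma 2.1]{Sey}) reads
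\[
\tr_{\omega_\varphi}\ddc\log T\ge \frac{\Delta\log f}{T}-B\tr_{\omega_\varphi}\omega,
\]
with $B\geq0$ depending on the curvature of $\omega$. Thus $\Phi=\log T-(B+1)\varphi$ satisfies \eqref{visc} on all of $M$, with $H=B+1+(\Delta\log f)_-/T$. Apply \eqref{integrated} with $\sigma=q-1$ and $t_0=-\infty$:
\[
\int_MT^q\omega^n\le C\int_MT^{q-1}f\omega^n+C\int_MT^{q-n}f\,(\Delta\log f)_-^{n-1}\omega^n .
\]
By H\"older's inequality,
\[
\|T\|_{L^q}\le C\|f\|_{L^q}+C\big\|f(\Delta\log f)_-^{n-1}\big\|_{L^{q/n}}^{1/n}.
\]
We have $f(\Delta\log f)_-^{n-1}\le C(|\nabla^2h|+|\nabla h|^2/h)^{n-1}$, and $(n-1)q/n=p$. Finally, as in \cite{LV},
\[
\int_M\frac{|\nabla h|^{2p}}{h^p}=\frac1{p-1}\int_M\frac{\operatorname{div}(|\nabla h|^{2p-2}\nabla h)}{h^{p-1}}\le C\int_M\left(\frac{|\nabla h|^2}h\right)^{p-1}|\nabla^2h| .
\]
So $\||\nabla h|^2/h\|_{L^p}\le C\|\nabla^2h\|_{L^p}$. Hence $\Delta\varphi$ is bounded in $L^q$, and linear theory finishes the proof.
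\end{proof}

\section{A differential inequality for ball averages}

Let $B$ be the unit ball of $\CC^n$, and let $d\zeta$ be Lebesgue measure on $B$, normalized to have mass one. For a function $\cA$ on $B$ with values in positive Hermitian forms, define the inner and outer averages
\[
\cA^-=(n+1)\int_B(1-|\zeta|^2)\cA\,d\zeta,\qquad \cA^+=\frac{n+1}n\int_B|\zeta|^2\cA\,d\zeta .
\]
Both weights have mean one and are at most $n+1$, and
\[
\int_B\cA\,d\zeta=\frac{\cA^-+n\cA^+}{n+1}.
\]
For a complex linear form $\ell$, let $\cA_\ell(\zeta)$ be the pullback of $\cA(\zeta)$ by the map $v\mapsto v+\ell(v)\zeta$. Then $\det\cA_\ell(\zeta)=|1+\ell(\zeta)|^2\det\cA(\zeta)$.

The next lemma is a strict form of the concavity of $\det^{1/n}$, uniform in $\ell$.

\begin{lemma}\label{gain}
For each $0<\kappa<1$ there is $\delta=\delta(n,\kappa)\in(0,1)$ with the following property. Let $\cA$ be continuous on $\overline B$, and put $g=(\det\cA)^{1/n}$. Suppose that
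\[
\tr\cA^+\le(1-\kappa)\tr\cA^-,\qquad \int_B(g(0)-g)_+\,d\zeta\le\delta g(0).
\]
Then for every $\ell$, the form $\cB=\int_B\cA_\ell\,d\zeta$ satisfies $(\det\cB)^{1/n}\ge(1+\delta)g(0)$.
\end{lemma}

\begin{proof}
We may assume $g(0)=1$. For $\lambda>0$ we have $\frac{\lambda+n}{n+1}\ge\lambda^{1/(n+1)}$. If $\lambda\ge(1-\kappa/2)^{-1}$, this holds with an extra factor $1+c_\kappa>1$ on the right. Choose $\ell_0\in(0,1)$ so small that
\[
(1-\kappa)\Big(\frac{1+\ell_0}{1-\ell_0}\Big)^2\le1-\frac\kappa2,\qquad(1+c_\kappa)(1-\ell_0)^2>1 .
\]

Suppose first that $|\ell|\le\ell_0$, and put $\cB^\pm=(\cA_\ell)^\pm$. The ratio $\tr\cA_\ell/\tr\cA$ lies between $(1-\ell_0)^2$ and $(1+\ell_0)^2$. So $\tr\cB^+\le(1-\kappa/2)\tr\cB^-$. Hence one of the eigenvalues $\lambda_a$ of $\cB^-$ with respect to $\cB^+$ is at least $(1-\kappa/2)^{-1}$, and
\[
\det\cB=\det\cB^+\prod_{a=1}^n\frac{\lambda_a+n}{n+1}\ge(1+c_\kappa)(\det\cB^-)^{\frac1{n+1}}(\det\cB^+)^{\frac n{n+1}} .
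\]
By concavity, $(\det\cB^\pm)^{1/n}\ge(1-\ell_0)^{2/n}(1-(n+1)\delta)$. The claim follows if $\delta$ is small.

Suppose now that $|\ell|\ge\ell_0$, and let $J(t)=\int_B|1+t\zeta_1|^{2/n}d\zeta$. For $t>0$ the integrand is subharmonic and not harmonic, so $J(t)>1$. Moreover $t^{-2/n}J(t)$ has a positive limit at infinity. So there is $c_0>0$ with $J(t)\ge1+c_0(1+t)^{2/n}$ for $t\ge\ell_0$. By concavity,
\[
(\det\cB)^{1/n}\ge\int_Bg\,|1+\ell(\zeta)|^{2/n}d\zeta\ge J(|\ell|)-\delta(1+|\ell|)^{2/n}\ge1+\delta,
\]
provided $\delta\le c_0/2$.
\end{proof}

Fix finitely many holomorphic charts $z$, indexed by $i$, each defined on a neighborhood of $\{|z|\le4\}$, such that the sets $\{|z|<1\}$ cover $M$. In each chart write $\omega=\ddc\rho_i$ and set
\[
u_i=\rho_i+\varphi,\qquad g_i=\big(\det (u_i)_{a\bar b}\big)^{1/n}.
\]
So $g_i$ is $f^{1/n}$ times a fixed smooth positive function. For a point $x$ with coordinate $|z|\le2$, and for $0<r\le1$, put
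\[
w_i(x,r)=\int_Bu_i(z+r\zeta)\,d\zeta-u_i(z)>0 .
\]
Let $\tau=\log r$ and $\cA(\zeta)=\big((u_i)_{a\bar b}(z+r\zeta)\big)$. Integration by parts gives, for $w=w_i$,
\[
w_\tau=2r^2\int_B(1-|\zeta|^2)\tr\cA\,d\zeta .
\]
Writing this as an integral over the ball of radius $r$ and differentiating, we get $w_{\tau\tau}=-2nw_\tau+4r^2\int_B\tr\cA\,d\zeta$. Therefore
\begin{equation}\label{radial}
\frac{w_{\tau\tau}}{w_\tau}=2-2n+2n\,\frac{\tr\cA^+}{\tr\cA^-}.
\end{equation}

Let $B(x,r)$ denote geodesic balls of $\omega$, and set
\[
\nu(x,r)=r^{2-2n}\mu(B(x,r)),\qquad r_k=2^{-k}.
\]
The formula for $w_\tau$ shows that $C^{-1}\nu(x,r/C)\le w_\tau\le C\nu(x,Cr)$. Integrating in $\tau$, we find $C_1=2^{l_0}\ge2$, depending only on the charts, such that
\begin{equation}\label{compare}
\begin{gathered}
w_i(x,r)\le C_1w_{i'}(x,C_1r),\qquad \nu(x,r)\le C_1w_i(x,C_1r),\\
w_i(x,r_k)\le C_1\sum_{l\ge k-l_0}\nu(x,r_l),
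\end{gathered}
\end{equation}
whenever the terms are defined.

Fix $0<\beta_0<2$ and $\beta_1>0$. Let $\Lambda:\RR\to\RR$ be a smooth concave function with
\begin{equation}\label{Lambda}
0<\Lambda'\le\beta_1,\qquad \frac1{\Lambda'}-\frac{\Lambda''}{(\Lambda')^2}\le\beta_0 .
\end{equation}
In particular $\Lambda'\ge1/\beta_0>1/2$. The basic example is $\Lambda(y)=y/\beta_0$. For constants $A,N$ and $r_*=r_{k_*}$ to be chosen, define
\[
\phi_i(x,r)=\Lambda(\log w_i(x,r))-\log r-A\varphi(x)-N|z|^2 .
\]
Let $\Phi(x)$ be the maximum of $\phi_i(x,r)$ over $0<r\le r_*$ and over all charts in which $|z|\le2$. Since $\varphi$ is smooth, $w_i=O(r^2)$, and so $\phi_i\to-\infty$ uniformly as $r\to0$. Hence the maximum is attained and $\Phi$ is upper semicontinuous. For a further constant $R\geq1$, we measure the oscillation of the density by
\[
O_{i,k}(x)=\inf_{L}\int_B\big|g_i(z+Rr_k\zeta)-g_i(z)-L(\zeta)\big|\,d\zeta,
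\]
where $L$ ranges over real linear forms.

\begin{proposition}\label{diffineq}
There are constants $A,N,R,C$ and $k_*>l_0$, depending only on $M,\omega,p_0,K,\beta_0,\beta_1$, such that $Rr_*\le1$ and the following holds with $t_0=\Lambda(0)+C$. The function $\max(\Phi,t_0)$ is continuous, and there is an upper semicontinuous $H\ge0$ such that:
\begin{enumerate}
\item $\tr_{\omega_\varphi}(\omega-\ddc\Phi)\le nH$ on $\{\Phi>t_0\}$ in the viscosity sense.
\item If $H(x)>0$, there are a chart $i$ with $|z|\le2$ and an integer $k\ge k_*$ such that, with $w=w_i(x,r_k)$,
\[
H(x)\le\frac Cw,\qquad \big|\Phi(x)-\Lambda(\log w)+\log r_k\big|\le C,\qquad g_i(x)\le C\,O_{i,k}(x).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} Let $\delta$ be given by Lemma \ref{gain} for $\kappa=\frac{2-\beta_0}{2n}$. The constant $R$ will depend only on $n$ and $\delta$. Choose $N$ with $3N>(1+\beta_1)\log C_1$. Then choose $A\ge1$ with $A\omega\ge\omega+N\ddc|z|^2$ in every chart. By Ko\l odziej's H\"older estimate, we can choose $k_*>l_0$ so that $Rr_*\le1$ and
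\begin{equation}\label{small}
w_i(x,r)\le\frac\delta{2A}<1\qquad\text{for }r\le r_* .
\end{equation}
Put $t_0=\Lambda(0)+\log(C_1/r_*)+A\|\varphi\|_{L^\infty}+1$.

Call $(i,x,r)$ \emph{extremal} if $\phi_i(x,r)=\Phi(x)\ge t_0$. For such a triple, $r<r_*/C_1$ by \eqref{small} and the choice of $t_0$. Also $|z|<2$. Otherwise, take a chart $i'$ in which $x$ has coordinate of norm less than $1$. Then \eqref{compare} gives
\[
\phi_{i'}(x,C_1r)\ge\phi_i(x,r)-(1+\beta_1)\log C_1+3N>\Phi(x),
\]
which is impossible. It follows that $\Phi$ is lower semicontinuous at each point of $\{\Phi\ge t_0\}$. So $\max(\Phi,t_0)$ is continuous, and the extremal triples form a compact set.

Call an extremal triple \emph{rough} if
\begin{equation}\label{rough}
\int_B\big(g_i(z)-g_i(z+r\zeta)\big)_+d\zeta\ge\delta g_i(z).
\end{equation}
Let $H(x)$ be the maximum of $(A+\beta_1)/w_i(x,r)$ over the rough triples at $x$, and let $H(x)=0$ if there are none. Since \eqref{rough} is a closed condition, $H$ is upper semicontinuous.

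\emph{Step 2: proof of (1).} Suppose that $P+\Phi$ has a local maximum at a point $x$ with $\Phi(x)>t_0$. Choose an extremal triple $(i,x,r)$ and drop the index $i$. Write $\lambda(w)=\Lambda(\log w)$. Since $\lambda(w)-\tau$ has an interior maximum in $\tau$,
\[
\lambda'w_\tau=1,\qquad \lambda'w_{\tau\tau}+\lambda''w_\tau^2\le0 .
\]
Thus $w_{\tau\tau}/w_\tau\le-\lambda''/(\lambda')^2\le\beta_0$, by \eqref{Lambda}. Now \eqref{radial} gives
\begin{equation}\label{tracegap}
\tr\cA^+\le(1-\kappa)\tr\cA^- .
\end{equation}

Next we let the radius vary with the point. As $w_\tau>0$, there is a complex linear form $h$ such that
\[
\tilde w(y)=w\big(y,\,r|e^{h(y-z)}|\big)
\]
has vanishing gradient at $y=z$. The ball is invariant under $\zeta\mapsto e^{\sqrt{-1}\vartheta}\zeta$, so
\[
\tilde w(y)=\int_Bu\big(y+re^{h(y-z)}\zeta\big)d\zeta-u(y).
\]
The maps $y\mapsto y+re^{h(y-z)}\zeta$ are holomorphic. Identifying Hermitian forms with $(1,1)$-forms, we therefore have at $z$
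\[
\ddc\tilde w=\cB-\omega_\varphi,\qquad \cB=\int_B\cA_\ell\,d\zeta,\quad \ell=rh .
\]
The smooth function
\[
P(y)+\lambda(\tilde w(y))-\log r-\operatorname{Re}h(y-z)-A\varphi(y)-N|y|^2
\]
lies below $P+\Phi$ near $z$ and equals it at $z$. So it has a local maximum there. Using $d\tilde w(z)=0$ and the choice of $A$, we obtain
\[
\omega_P\le(\lambda'+A)\,\omega_\varphi-\lambda'\cB .
\]
By the arithmetic-geometric mean inequality,
\[
\frac1n\tr_{\omega_\varphi}\omega_P\le A+\lambda'\left(1-\frac{(\det\cB)^{1/n}}{g(z)}\right),\qquad\text{where }\ \frac1{2w}\le\lambda'\le\frac{\beta_1}w .
\]
If the triple is rough, the right side is at most $(A+\beta_1)/w\le H(x)$. If it is not, Lemma \ref{gain} applies by \eqref{tracegap}. The right side is then at most $A-\delta/(2w)$, which is nonpositive by \eqref{small}.

\emph{Step 3: proof of (2).} Take a rough triple realizing $H(x)$, and choose $k\geq k_*$ with $r_k/2<r\le r_k$. Since $2r\le r_*$, we have $\phi_i(x,2r)\le\phi_i(x,r)$. As $\Lambda'>1/2$, this gives
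\[
w_i(x,r)\le w_i(x,r_k)\le w_i(x,2r)\le4w_i(x,r).
\]
The first two inequalities of (2) follow.

For the third, let $L$ realize $O=O_{i,k}(x)$. Since $g_i\ge0$, we have $\int_BL_-\,d\zeta\le g_i(z)+O$. Hence $|L|\le C_n(g_i(z)+O)$. Restricting to the ball of radius $r$, we get from \eqref{rough}
\[
\delta g_i(z)\le\int_B|g_i(z+r\zeta)-g_i(z)|\,d\zeta\le\frac{C_n}R\big(g_i(z)+O\big)+(2R)^{2n}O .
\]
Take $R=\max(1,2C_n/\delta)$.
\end{proof}

\section{Application to Calder\'on-Zygmund estimate}

Fix $s,q$ as in Theorem \ref{CZ}, and put
\[
\alpha=s+\frac2n,\qquad \sigma=\alpha q-2=\alpha(q-n)+ns,\qquad \beta=\frac\sigma{q-1}.
\]
Then $0<\alpha<2$ and $0<\beta<2$. Write $\cN=\|f^{1/n}\|_{W^{s,q}}$. The normalization of $f$ gives $\cN\ge c>0$. For $k\ge0$ define
\[
b_k(x)=r_k^{-\alpha}\nu(x,r_k),\qquad E_k=r_k^{2-\alpha}\int_Mb_k^{q-1}d\mu=r_k^{-\sigma}\int_M\nu(x,r_k)^{q-1}d\mu,
\]
and let $S^q=\sum_{k\geq0}E_k$. This sum is finite because $\varphi$ is smooth and $\alpha<2$. We shall prove that $S\le C\cN$.

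The first lemma is a version of Wolff's inequality (see \cite[Sections 3.6 and 4.5]{AH}). It depends on the positivity of $\mu$. We include a proof.

\begin{lemma}\label{Wolff}
For every $\rho>0$ we have $\big\|(\sum_{k\ge1}b_k^\rho)^{1/\rho}\big\|_{L^q}\le C_\rho S$.
\end{lemma}

\begin{proof}
Let $1\le k\le l$. If $x\in B(y,r_l)$, then $b_k(x)\le Cb_{k-1}(y)$. So by Fubini's theorem,
\begin{equation}\label{orth}
\int_Mb_k^{q-1}b_l\,\omega^n\le Cr_l^{2-\alpha}\int_Mb_{k-1}^{q-1}d\mu\le C\,2^{-(2-\alpha)(l-k)}E_{k-1}.
\end{equation}
In particular $\|b_k\|_{L^q}^q\le CE_{k-1}$.

The left side of the lemma decreases in $\rho$, so we may assume $\rho=q/m$ with an integer $m\ge2$. Expand $(\sum_kb_k^{q/m})^m$. For $k_1\le\dots\le k_m$, H\"older's inequality gives
\[
\int_M\prod_{a=1}^m b_{k_a}^{q/m}\le\Big(\int_Mb_{k_1}^{q-1}b_{k_m}\Big)^{\frac1m}\|b_{k_1}\|_{L^q}^{\frac1m}\|b_{k_m}\|_{L^q}^{\frac{q-1}m}\prod_{1<a<m}\|b_{k_a}\|_{L^q}^{\frac qm}.
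\]
By \eqref{orth}, this is at most $C\,2^{-(2-\alpha)(k_m-k_1)/m}\sum_aE_{k_a-1}$. If one index and the difference $d=k_m-k_1$ are fixed, there are at most $(2d+1)^{m-1}$ such tuples. Summing gives $CS^q$.
\end{proof}

For $j\in\ZZ$ we apply Proposition \ref{diffineq} to
\[
\Lambda_j(y)=\frac y\beta-\epsilon\sqrt{1+(y-j)^2}.
\]
We fix $\epsilon>0$ so small that \eqref{Lambda} holds with constants $\beta_0<2$ and $\beta_1$ independent of $j$. The constants of the proposition are then independent of $j$ as well. Denote the resulting functions by $\Phi_j,H_j$ and the threshold by $t_j$. Note that $t_j\le C-\epsilon|j|$, and
\begin{equation}\label{weight}
e^{\sigma\Lambda_j(\log w)}\asymp w^{q-1}e^{-\sigma\epsilon|\log w-j|}.
\end{equation}
Thus $\Phi_j$ looks for the smallest radius at which the ball averages of $\varphi$ rise by about $e^j$.

For $k\ge k_*$ set
\[
a_k=\sum_{l\ge k-l_0}2^{-\alpha(l-k)}b_l,\qquad
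G_k=\begin{cases}r_k^{-s}\max_iO_{i,k}&\text{if }s>0,\\ f^{1/n}&\text{if }s=0,\end{cases}
\]
where $O_{i,k}$ is extended by zero outside $\{|z|\le2\}$. By \eqref{compare}, $w_i(x,r_k)\le C_1r_k^\alpha a_k(x)$. We have $\sum_ka_k^\rho\le C_\rho\sum_{l\ge1}b_l^\rho$, by subadditivity if $\rho\le1$ and by Young's inequality if $\rho>1$. Hence
\begin{equation}\label{ak}
\Big\|\Big(\sum_ka_k^\rho\Big)^{1/\rho}\Big\|_{L^q}\le C_\rho S\qquad\text{for all }\rho>0 .
\end{equation}
In the situation of Proposition \ref{diffineq}(2) we have $f(x)\le Cr_k^{ns}G_k(x)^n$.

\begin{lemma}\label{osc}
If $s>0$, then $\sum_k\|G_k\|_{L^q}^q\le C\cN^q$.
\end{lemma}

\begin{proof}
This is a standard property of mean oscillations; compare \cite{Do}. Cut $g_i$ off outside $\{|z|\le3\}$. The quantity $O_{i,k}$ is subadditive as a function of $g_i$. Its $L^q$-norm is at most $2\|g_i\|_{L^q}$. By Taylor's formula, that norm is also at most $Cr_k^2\|\nabla^2g_i\|_{L^q}$. So it is bounded by a constant times the $K$-functional of $g_i$ for the pair $(L^q,W^{2,q})$ at the parameter $r_k^2$. The sum in the lemma is therefore controlled by the norms of the $g_i$ in $(L^q,W^{2,q})_{s/2,q}=B^s_{q,q}$. This Besov space contains $W^{s,q}$ because $q\ge2$; see \cite[Theorems 6.2.4 and 6.4.4]{BL}.
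\end{proof}

\begin{proof}[Proof of Theorem \ref{CZ}]
Apply \eqref{integrated} to each $\Phi_j$ and sum. Since $\sum_je^{\sigma t_j}\le C$,
\begin{equation}\label{summed}
\int_M\sum_je^{\sigma\Phi_j}\,d\mu\le C+\int_M\sum_je^{\sigma\Phi_j}H_j^{n-1}f\,\omega^n .
\end{equation}

We first bound the left side from below. Given $x$, choose a chart with $|z|<1$. Group the indices $k\ge k_*$ according to the integer part $j$ of $\log w_i(x,r_k)$. Each group is finite. Since $\sigma>0$, the sum of $w_i(x,r_k)^{q-1}r_k^{-\sigma}$ over a group is at most $C$ times its last term. By \eqref{weight}, that term is at most $Ce^{\sigma\Phi_j(x)}$. Using \eqref{compare} we get
\[
\sum_{k\ge k_*+l_0}r_k^{-\sigma}\nu(x,r_k)^{q-1}\le C\sum_je^{\sigma\Phi_j(x)} .
\]
The finitely many $E_k$ with $k<k_*+l_0$ are bounded, because $\mu(M)=\int_M\omega^n$. So $S^q$ is at most $C$ plus $C$ times the left side of \eqref{summed}.

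We now bound the right side from above. By Proposition \ref{diffineq}(2) and \eqref{weight},
\[
e^{\sigma\Phi_j}H_j^{n-1}f\le C\sum_{i}\sum_{k\geq k_*}w_i(x,r_k)^{q-n}\,e^{-\sigma\epsilon|\log w_i(x,r_k)-j|}\,r_k^{ns-\sigma}G_k^n .
\]
The exponential factor has bounded sum over $j$. Also $ns-\sigma=-\alpha(q-n)$ and $q\ge n$. We arrive at
\begin{equation}\label{master}
S^q\le C+C\int_M\sum_ka_k^{q-n}G_k^n\,\omega^n .
\end{equation}

If $s>0$, we use H\"older's inequality on $M\times\mathbb N$, together with \eqref{ak} for $\rho=q$ and Lemma \ref{osc}. The integral in \eqref{master} is then at most $CS^{q-n}\cN^n$. If $s=0$, then $q>n$ and $G_k^n=f$. By \eqref{ak} with $\rho=q-n$, the integral is at most
\[
\|f\|_{L^{q/n}}\Big\|\Big(\sum_ka_k^{q-n}\Big)^{\frac1{q-n}}\Big\|_{L^q}^{q-n}\le CS^{q-n}\cN^n .
\]
Since $S$ is finite and $\cN\geq c$, in both cases
\begin{equation}\label{Sbound}
S\le C\cN .
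\end{equation}

It remains to recover the Sobolev norm. We have
\[
(1-\Delta)^{\frac\alpha2}\varphi=(1-\Delta)^{\frac\alpha2-1}\big(\varphi+n-(n+\Delta\varphi)\big).
\]
The kernel of $(1-\Delta)^{\frac\alpha2-1}$ is bounded by $Cd(x,y)^{2-\alpha-2n}$. Splitting $M$ into dyadic annuli about $x$ gives
\begin{equation}\label{kernel}
\big|(1-\Delta)^{\frac\alpha2}\varphi(x)\big|\le C+C\sum_{k\ge1}r_k^{-\alpha}\nu(x,r_k).
\end{equation}
Lemma \ref{Wolff} with $\rho=1$ and \eqref{Sbound} now give $\|\varphi\|_{W^{\alpha,q}}\le C\cN$. Inequality \eqref{Lp} is the case $s=0$, $q=np$.
\end{proof}

For $s>0$ the proof uses only the $B^s_{q,q}$-norm of $f^{1/n}$, and $W^{\alpha,q}\subset B^\alpha_{q,q}$. So Theorem \ref{CZ} also holds if the fractional spaces are taken in the sense of Slobodeckij.

\section{Application to gradient estimate}

Theorem \ref{CZ} says that the set where $\varphi$ oscillates strongly at a given scale has small volume. Inserted into the ABP argument, this information shows that the set is empty.

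\begin{proof}[Proof of Theorem \ref{Holder}]
If $q=n$, then $s>0$. By Sobolev embedding we may then increase $q$ and decrease $s$ by arbitrarily small amounts. So assume $q>n$. Let $0<\gamma<\alpha-\frac2q$, and choose $1<p<q/n$ with $(\alpha-\gamma)q/p>2$.

Apply Proposition \ref{diffineq} with $\Lambda(y)=y/\gamma$. Define $a_k$ and $G_k$ as in Section 4, with the constants of this application. By \eqref{ak}, \eqref{Sbound} and Lemma \ref{osc},
\[
\|a_k\|_{L^q}+\|G_k\|_{L^q}\le C\cN .
\]
Let $t>t_0$. If $\Phi(x)\ge t$ and $H(x)>0$, then the number $w$ of Proposition \ref{diffineq}(2) is at least $ce^{\gamma t}r_k^\gamma$. Therefore
\[
F:=H^nf\,\mathbf 1_{\{\Phi\ge t\}}\le Ce^{-n\gamma t}\sum_kr_k^{n(s-\gamma)}G_k^n\,\mathbf 1_{D_k},\qquad D_k=\{a_k\ge ce^{\gamma t}r_k^{\gamma-\alpha}\}.
\]
By Chebyshev's inequality, $D_k$ has volume at most $C(\cN e^{-\gamma t}r_k^{\alpha-\gamma})^q$. H\"older's inequality gives
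\[
\|F\|_{L^p}\le C(\cN e^{-\gamma t})^{q/p}\sum_kr_k^{(\alpha-\gamma)q/p-2}\le C(\cN e^{-\gamma t})^{q/p}.
\]

Choose $t>t_0$ with $e^{\gamma t}=C'\cN$ and $C'$ large, so that $\|F\|_{L^p}$ is small. Since $F$ is upper semicontinuous, there is a smooth $h>F$ with $\int_Mh\omega^n=\int_M\omega^n$ and $\|h\|_{L^p}\le C$. Solve $\omega_P^n=h\omega^n$ with $\omega_P>0$. By \cite{K98}, the oscillation of $P$ is at most $C$.

Let $x$ be a maximum point of $P+\Phi$. If $\Phi(x)\ge t$, then Proposition \ref{diffineq}(1) and the arithmetic-geometric mean inequality give $h\le H^nf=F$ at $x$. This is a contradiction. Hence $\Phi(x)<t$, and so $\Phi\le t+C$ on $M$. By \eqref{compare},
\[
\nu(x,r)\le C\cN r^\gamma\qquad\text{for all }x\in M,\ 0<r\le1 .
\]
Inequality \eqref{kernel} holds with any exponent $\gamma'\in(0,\gamma)$ in place of $\alpha$. It gives $\|(1-\Delta)^{\gamma'/2}\varphi\|_{L^\infty}\le C\cN$, which bounds $\varphi$ in $C^{\gamma''}$ for all $\gamma''<\gamma'$. As $\gamma$ was arbitrary, the theorem follows.
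\end{proof}

\begin{proof}[Proof of Corollary \ref{gradient}]
Parts (1) and (2) are Theorem \ref{CZ} with $s=1-\frac2n$. In (3) we have $q>2$, so after decreasing $s$ we may assume $1-\frac2n+\frac2q<s<2-\frac2n$. Then Theorem \ref{Holder} applies with some $\gamma>1$. For the last assertion take $s=1$ if $n\ge3$, and let $s$ increase to $1$ if $n=2$.
\end{proof}

\appendix
\section{Sharpness of the exponents}

The examples are modelled on the function $|z_1|^\gamma(1+|z'|^2)$, which also governs the optimal H\"older exponent (see \cite{JLZ} and the references there). The notation in this appendix is local. For $q'=\infty$ we read $W^{\alpha',q'}$ as $C^{\alpha'}$.

\begin{proposition}\label{sharp}
Let $s,q$ be as in Theorem \ref{CZ}. Let $0<\alpha'\le2$ and $1<q'\le\infty$ satisfy $\alpha'-\frac2{q'}>s+\frac2n-\frac2q$. On a flat torus there are smooth solutions of \eqref{CMA} for which $\|f^{1/n}\|_{W^{s,q}}$ is bounded and $\|\varphi\|_{W^{\alpha',q'}}\to\infty$.
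\end{proposition}

\begin{proof}
Let $M=E^n$ with $E=\CC/10(\ZZ+\sqrt{-1}\ZZ)$. Let $\omega=\sum_je_j$ with $e_j=\sqrt{-1}dz_j\wedge d\bar z_j$, and write $z=(z_1,z')$. Put $\gamma=s+\frac2n-\frac2q\in(0,2)$ and fix $0<\epsilon<\alpha'-\frac2{q'}-\gamma$. For small $\delta>0$ let
\[
L=\log\delta^{-2},\qquad\theta=\delta^{\gamma+\epsilon},\qquad\Theta=\theta L^3 .
\]

Choose a smooth $b\ge0$ on $E$ which vanishes on the disc of radius $2$ and is not identically zero. Let $a=(cb+\Theta^{1/n})^n$, where the bounded constant $c>0$ makes the mean of $a$ equal to one. Then
\[
e_1+\sum_{j\ge2}a(z_j)e_j=\omega+\ddc\varphi_0
\]
for a smooth function $\varphi_0(z')$. Choose a cutoff $\chi(z')$ equal to $1$ for $|z'|\le\frac12$ and to $0$ for $|z'|\ge1$. Choose a cutoff $\eta(z_1)$ equal to $1$ for $|z_1|\le1$ and to $0$ for $|z_1|\ge2$. Set $\psi=-L\chi$ and $\varrho^2=|z_1|^2+e^\psi$. Up to an additive constant, define
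\[
\varphi=\varphi_0+\theta\eta\log\varrho^2 .
\]
We check that $\omega_\varphi>0$ and estimate $g=f^{1/n}$ in three regions.

For $|z'|\ge1$ we have $\psi=0$. There $\omega_\varphi$ is diagonal and positive, and
\[
g=\big(1+\theta\,\partial_1\partial_{\bar1}(\eta\log(1+|z_1|^2))\big)^{1/n}\prod_{j\ge2}\big(cb(z_j)+\Theta^{1/n}\big)
\]
is bounded in $C^2$.

For $|z'|\le2$ and $|z_1|\ge1$, the $m$-th derivatives of $\eta\log\varrho^2$ are $O(L^m)$. So $\omega_\varphi$ equals $e_1+\Theta\sum_{j\ge2}e_j$ up to a relative error $O(1/L)$. Also $|\nabla^mf|\le CL^mf$ for $m\le2$.

For $|z'|\le2$ and $|z_1|\le1$, put $\xi=dz_1-z_1\partial\psi$. Direct computation gives
\[
\omega_\varphi=e_1+\Theta Q+\theta\frac{e^\psi}{\varrho^4}\sqrt{-1}\,\xi\wedge\bar\xi,\qquad Q=\sum_{j\ge2}e_j+\frac{e^\psi}{L^3\varrho^2}\ddc\psi .
\]
Here $Q=\sum_{j\ge2}e_j+O(L^{-2})$. So $\omega_\varphi>0$, and
\[
f=\Theta^{n-1}\det Q\left(1+\theta\frac{e^\psi}{\varrho^4}+\frac{e^\psi|z_1|^2}{L^3\varrho^4}|\partial\psi|_Q^2\right).
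\]
The last term in the bracket is $O(1/L)$. Each differentiation costs at most a factor $CL/\varrho$, so $|\nabla^mf|\le C(L/\varrho)^mf$ for $m\le2$.

Let $R=\max(\delta,\min(|z_1|,1))$. The last two cases show that on $\{|z'|\le2\}$,
\[
|\nabla^mg|\le L^CR^{-m}\big(\theta^{1-1/n}+\theta R^{-2/n}\big),\qquad m\le2 .
\]
Multiply $g$ by a cutoff in $z'$ which equals $1$ on $\{|z'|\le1\}$ and is supported in $\{|z'|\le2\}$. The remainder is bounded in $C^2$. Split the product by a dyadic partition of unity in $z_1$ into $O(L)$ pieces, one for each dyadic size of $R\in[\delta,1]$. Each piece has support of volume $O(R^2)$. By interpolation between $L^q$ and $W^{2,q}$, its $W^{s,q}$-norm is at most
\[
L^CR^{\frac2q-s}\big(\theta^{1-1/n}+\theta R^{-2/n}\big)=L^C\big((\theta R^{-\gamma})^{1-1/n}R^{\frac{2-\gamma}n}+\theta R^{-\gamma}\big).
\]
Since $\theta R^{-\gamma}\le\delta^\epsilon$, the sum of these norms tends to zero. So $\|g\|_{W^{s,q}}$ is bounded.

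On the other hand, $\varphi=\varphi_0(z')+\theta\log(|z_1|^2+\delta^2)$ for $|z'|\le\frac12$ and $|z_1|\le1$. Its second difference in $z_1$ with step $\delta$ is at least $c'\theta$ on a set of volume at least $c'\delta^2$. The $L^{q'}$-norm of this second difference is at most $C\delta^{\alpha'}\|\varphi\|_{W^{\alpha',q'}}$. Hence
\[
\|\varphi\|_{W^{\alpha',q'}}\ge c''\delta^{\gamma+\epsilon-\alpha'+2/q'}\to\infty.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.
\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.
\bibitem{B03} Z. B\l ocki, Regularity of the degenerate Monge-Amp\`ere equation on compact K\"ahler manifolds, \emph{Math. Z.} 244 (2003).
\bibitem{B09} Z. B\l ocki, A gradient estimate in the Calabi-Yau theorem, \emph{Math. Ann.} 344 (2009).
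\bibitem{CC} X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, \emph{J. Amer. Math. Soc.} 34 (2021).
\bibitem{CH} X. Chen and W. He, The complex Monge-Amp\`ere equation on compact K\"ahler manifolds, \emph{Math. Ann.} 354 (2012).
\bibitem{De} J.-P. Demailly, Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection, in \emph{Contributions to complex analysis and analytic geometry}, Vieweg, 1994.
\bibitem{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, H\"older continuous solutions to Monge-Amp\`ere equations, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{DK} S. Dinew and S. Ko\l odziej, A priori estimates for complex Hessian equations, \emph{Anal. PDE} 7 (2014).
\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985).
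\bibitem{GPS} B. Guo, D. H. Phong and J. Sturm, Green's functions and complex Monge-Amp\`ere equations, \emph{J. Differential Geom.} 127 (2024).
\bibitem{GPT23} B. Guo, D. H. Phong and F. Tong, On $L^\infty$ estimates for complex Monge-Amp\`ere equations, \emph{Ann. of Math.} 198 (2023).
\bibitem{GPT24} B. Guo, D. H. Phong and F. Tong, A new gradient estimate for the complex Monge-Amp\`ere equation, \emph{Math. Ann.} 388 (2024).
\bibitem{GS} B. Guo and J. Song, Gradient estimates for fully nonlinear equations on K\"ahler manifolds, arXiv:2612.33676.
\bibitem{JLZ} X. Jin, J. Liu and X. Zhang, Sharp H\"older estimates for complex $k$-Hessian equations on compact K\"ahler manifolds, arXiv:2612.26292.
\bibitem{Ki} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, \emph{Invent. Math.} 49 (1978).
\bibitem{K98} S. Ko\l odziej, The complex Monge-Amp\`ere equation, \emph{Acta Math.} 180 (1998).
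\bibitem{K03} S. Ko\l odziej, The Monge-Amp\`ere equation on compact K\"ahler manifolds, \emph{Indiana Univ. Math. J.} 52 (2003).
\bibitem{K08} S. Ko\l odziej, H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds, \emph{Math. Ann.} 342 (2008).
\bibitem{LWZ} H. Li, B. Wang and K. Zheng, Global $C^{2,\alpha}$ estimate for complex Monge-Amp\`ere equations on compact K\"ahler manifolds, arXiv:2610.14870.
\bibitem{LV} P.-L. Lions and C. Villani, R\'egularit\'e optimale de racines carr\'ees, \emph{C. R. Acad. Sci. Paris} 321 (1995).
\bibitem{Liu} Junbang Liu, Complex Alexandrov-Bakelman-Pucci estimate and its applications, arXiv preprint, October 2024.
\bibitem{Sey} R. Seyyedali, Second order estimates for complex Monge-Amp\`ere equations with continuous right-hand side on compact K\"ahler manifolds, arXiv:2612.42415.
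\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, \emph{J. Differential Geom.} 109 (2018).
\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I, \emph{Comm. Pure Appl. Math.} 31 (1978).
\end{thebibliography}

\end{document}
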